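\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\wM}{\widetilde M}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\GL}{\operatorname{GL}}
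\newcommand{\sm}{\smallsetminus}

\title[Analytic foliations and simple foliated flows]{Closed manifolds with analytic foliations and simple foliated flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed manifolds of dimension at least six with infinite cyclic fundamental group have a real analytic foliation of codimension one. In dimension at least eight and for any fundamental group, we give a necessary and sufficient condition for the existence of a transversely simple foliated flow, or of a transversely projective foliation. It depends only on the simple homotopy type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines, in high dimensions, which closed manifolds carry transversely simple foliated flows. These flows are the setting of the Lefschetz trace formula proposed by Deninger \cite{Den} and studied in \cite{AKL2}. \'Alvarez L\'opez, Kordyukov and Leichtnam \cite{AKL} described the transverse structure of their foliations, which leaves open the question of the manifolds where they exist. These foliations are transversely projective up to a change of the differentiable structure, so the question is part of an older one: which closed manifolds have a real analytic foliation of codimension one? By Thurston's theorem \cite{Thu2}, a smooth one exists just when the Euler characteristic vanishes. By Haefliger's theorem \cite{Hae}, there is no analytic one if the fundamental group is finite, and other restrictions on this group are known \cite{PT}. We answer the question completely when the group is infinite cyclic and the dimension is at least six.

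Let $M$ be a closed connected manifold of dimension $n$, with fundamental group $\Gamma$ and universal cover $\wM$. All foliations are smooth and of codimension one. A flow is \emph{foliated} if it sends leaves to leaves. Its generator then induces a vector field $\overline Z$ on every local transversal, and the flow is \emph{transversely simple} if all zeros of $\overline Z$ are non-degenerate. We say that $M$ \emph{has a transversely simple foliated flow} if some transversely oriented foliation on $M$ has one.

\begin{thm}\label{t: cyclic}
Suppose that $n\ge6$ and $\Gamma$ is infinite cyclic, generated by $t$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $M$ has a real analytic foliation.
\item $M$ has a transversely simple foliated flow.
\item $M$ has a foliation without null-homotopic closed transversals.
\item $H_*(\wM;\F_\ell)$ is finite for every prime $\ell$, and, for every eigenvalue $\lambda$ of $t$ on $H_*(\wM;\C)$, at least one of $\lambda$ and $\lambda^{-1}$ is an algebraic integer.
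\end{enumerate}
\end{thm}

If both $\lambda$ and $\lambda^{-1}$ are required to be algebraic integers, (iv) says that $H_*(\wM;\Z)$ is finitely generated. This is the condition of Browder and Levine \cite{BL} for $M$ to fiber over $S^1$. The two conditions are different, and neither follows from the fundamental group and the integral homology of $M$ (Example~\ref{ex: Delta}).

Now let $\Gamma$ be free abelian. For $\eta\in\Hom(\Gamma,\R)$ and $0\ne u\in\Z\Gamma$, let $\ini_\eta u$ be the sum of the terms of $u$ where $\eta$ is minimal; thus $\ini_0u=u$. Call $u$ \emph{$\eta$-monic} if $\ini_\eta u\in\pm\Gamma$.

\begin{thm}\label{t: abelian}
Let $\Gamma$ be free abelian of rank $r\ge1$. Suppose that $n\ge7$, or that $n=6$ and $r\le2$. Then $M$ has a transversely simple foliated flow if and only if there are $\xi,\eta\in\Hom(\Gamma,\Z)$ and $0\ne u\in\Z\Gamma$ such that $u$ annihilates $H_*(\wM;\Z)$ and
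\[
\ini_\eta u=u_+u_-\;,\quad\text{with $u_+$ $\xi$-monic and $u_-$ $(-\xi)$-monic}\;.
\]
In this case the foliation can be chosen real analytic.
\end{thm}

For arbitrary $\Gamma$, let $G$ be the group of diffeomorphisms of $\R$ that commute with $x\mapsto x+1$. Given a homomorphism $\rho:\Gamma\to G$, a \emph{$\rho$-foliation} is a foliation whose lift to $\wM$ is defined by a $\rho$-equivariant submersion $\wM\to\R$. Transversely oriented, transversely projective foliations are the $\rho$-foliations where $\rho$ has values in $\widetilde{\operatorname{PSL}}(2,\R)\subset G$. Theorem~\ref{t: criterion} characterizes the existence of a $\rho$-foliation in terms of two $3$-complexes and one chain complex. It has the following consequence.

\begin{thm}\label{t: invariance}
Let $f:N\to M$ be a simple homotopy equivalence of closed manifolds of dimension $n\ge8$. If $N$ has a $\rho f_*$-foliation, then $M$ has a $\rho$-foliation. Moreover, if $N$ has a transversely oriented, transversely projective foliation, or a transversely simple foliated flow, then so does $M$.
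\end{thm}

When $\rho$ acts by translations, $\rho$-foliations are given by closed $1$-forms without zeros. Their existence was characterized by Farrell \cite{Far} and Latour \cite{Lat}; see also \cite{Paj} for free abelian groups. These are the closest earlier results that we know. They use the real valued height on $\Gamma$ given by the periods, which is not available for general $\rho$.

Instead, we pair all handles of $M$ so that the incidence matrices have the form $I-B$, where $B$ raises heights in $\R$. Cancelling the pairs produces a flow without fixed points, and then a foliation transverse to it. The integer translations of $\R$ allow pairs of different indices to be treated independently. Several ingredients are borrowed: flows built from pairs of handles and matrices $I-B$ \cite{Asi,Fra}, the passage from flows to cross sections \cite{Fri}, the localization of such matrices \cite{FR}, matchings of cells \cite{For}, and upper and lower links \cite{BB}.

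We do not solve the analytic existence problem for every fundamental group, since an analytic foliation need not be a $\rho$-foliation.

\section{Preliminaries}\label{s: prelim}

Let $R=\Z\Gamma$. For a finite CW complex $Y$ mapping to $M$, let $C(Y)$ be the cellular chain complex of the cover induced by $\wM$, and similarly for pairs. Chain complexes consist of finitely generated free left $R$-modules, with bases given up to order and multiplication by $\pm\Gamma$. An \emph{elementary} complex is the identity map of $R$ placed in two consecutive degrees.

\subsection{Foliations modelled on the circle}\label{ss: circle}

The $\rho$-equivariant functions $\wM\to\R$ are the sections of the flat bundle $\EE=\Gamma\backslash(\wM\times\R)$. Since its fibers are oriented lines, we can identify $\EE$ with $M\times\R$, preserving the order of the fibers.

A transversely oriented foliation is called \emph{$\rho$-monotone} if some $\rho$-equivariant function $D:\wM\to\R$ is strictly increasing along all positively transverse paths. Every $\rho$-foliation is $\rho$-monotone, and $\rho$-monotone foliations have no null-homotopic closed transversals.

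Let $\psi^s$ be the flow of $\sin(2\pi x)\,\partial_x$ on $\R$. For $\xi\in\Hom(\Gamma,\R)$ and $\eta\in\Hom(\Gamma,\Z)$, define $\rho_{\xi,\eta}:\Gamma\to G$ by
\[
\rho_{\xi,\eta}(g)(x)=\psi^{\xi(g)}(x)+\eta(g)\;.
\]
Part~(iii) of the next lemma is a version of \cite[Proposition~6.3]{AKL}.

\begin{lem}\label{l: models}
\begin{enumerate}[(i)]
\item If $\rho$ acts by analytic diffeomorphisms and $M$ has a $\rho$-foliation, then it has a real analytic $\rho$-foliation.
\item Every $\rho_{\xi,\eta}$-foliation has a transversely simple foliated flow.
\item A transversely oriented foliation with a transversely simple foliated flow is $\rho_{\xi,\eta}$-monotone for some $\xi$ and $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
In~(i), $\EE$ is an analytic bundle. By \cite{Gra}, a smooth section is $C^1$-approximated by analytic maps $\sigma:M\to\EE$. The projection of $\sigma$ is an analytic diffeomorphism of $M$, and composing $\sigma$ with its inverse gives an analytic section. Being a submersion is a $C^1$-open condition.

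In~(ii), $\sin(2\pi x)\,\partial_x$ is invariant and has non-degenerate zeros. Using a partition of unity on $M$, lift it through the submersion to a $\Gamma$-invariant vector field on $\wM$.

Consider~(iii). Around a zero of $\overline Z$, there is a positively oriented transverse coordinate $y$ with $\overline Z=\varkappa y\partial_y$, unique up to homotheties \cite[Lemma~4.2 and Proposition~4.5]{AKL}. Compose $y\mapsto\sign(y)|y|^{2\pi/|\varkappa|}$ with a linearizing parametrization of $\psi$ at $0$ or $1/2$, according to the sign of $\varkappa$. This is an increasing topological conjugacy from the local flow of $\overline Z$ to $\psi$. Where $\overline Z\ne0$, the time of the flow gives such conjugacies with values in $(0,1/2)$ or $(1/2,1)$. Any two of these charts differ locally by a unique map $\psi^s+m$, with $s\in\R$ and $m\in\Z$. Their developing map is the required $D$.
\end{proof}

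\subsection{Triangulations}\label{ss: triangulations}

Let $\FF$ be a transversely oriented foliation on $M$. By the jiggling lemma \cite[Section~5]{Thu1}, there is a smooth triangulation $K$ whose edges are transverse to $\FF$. Direct them positively. The \emph{upper link} of a vertex $v$ is the full subcomplex of its link spanned by the ends of the edges leaving $v$. The \emph{lower link} is defined with the edges entering $v$.

Both links are contractible. Indeed, the tangent cones at $v$ of the simplices form a complete simplicial fan in $T_vM$, which identifies the link with the sphere of directions. The two open hemispheres cut out by $T_v\FF$ deformation retract onto the upper and lower links.

If $\FF$ has no null-homotopic closed transversals, the lift $\widetilde K$ has no directed cycles of edges. Then each of its simplices has a lowest vertex.

\subsection{Handles}\label{ss: handles}

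We use two consequences of the proof of the $s$-cobordism theorem \cite{Ker,Mil,Wal}.

\begin{lem}\label{l: realization}
Let $(W;\partial_-W,\partial_+W)$ be a compact connected cobordism of dimension $n\ge6$ such that both inclusions $\partial_\pm W\subset W$ are isomorphisms on $\pi_1$. Let $E$ be a complex in degrees $2,\dots,n-2$ that is simple homotopy equivalent to $C(W,\partial_-W)$. Then $W$ has a handle decomposition whose chain complex is the sum of $E$ and some elementary complexes. It can be chosen so that, in the universal cover, the number of points where an attaching sphere meets a belt sphere of the preceding index is the absolute value of their incidence number.
\end{lem}

\begin{proof}
The handles of index $0$, $1$, $n-1$ and $n$ can be eliminated. Add elementary complexes in degrees $2,\dots,n-2$ to both complexes. By Schanuel's lemma, applied from the lowest degree upwards, the equivalence becomes an isomorphism. Adding more elementary complexes moves the torsion of each degree to the next one. Since the total torsion vanishes, we can assume that the isomorphism is, in each degree, a product of elementary matrices and diagonal matrices with entries in $\pm\Gamma$. These operations are realized by births and slides of handles.

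The Whitney trick then removes the superfluous intersections. It also applies when one family of spheres has codimension two. In that case the complement of the family in the level set is the complement of some circles in $\partial_-W$ or $\partial_+W$, and so it has the fundamental group of $W$.
\end{proof}

The second one is the local form of the cancellation theorem \cite[Theorem~5.4 and its proof]{Mil}.

\begin{lem}\label{l: cancellation}
Let $\gamma$ be a transverse connecting orbit between two zeros of consecutive indices of the gradient of a Morse function. Let $U$ be a compact neighborhood of $\bar\gamma$ that contains no complete orbit outside $\bar\gamma$. For any neighborhood $V\subset U$ of $\bar\gamma$, the vector field can be changed inside $V$ so that $U$ contains no complete orbit, and in particular no zero.
\end{lem}

\section{Matched complexes}\label{s: matched}

Fix $\rho:\Gamma\to G$.

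\subsection{Algebraic matchings}

\begin{defn}
A square matrix $B=(b_{ij})$ over $R$ is \emph{increasing} if there are real numbers $x_i$, called \emph{heights}, such that $\rho(g)x_j>x_i$ whenever $g\in\Gamma$ occurs in $b_{ij}$. A complex $C$ is \emph{matched} if the basis of each $C_k$ splits into two sets, $P_k$ and $Q_k$, so that the $Q_k$-component of $\partial$ on $P_{k+1}$ is a square matrix $I-B_k$ with $B_k$ increasing.
\end{defn}

\begin{lem}\label{l: extensions}
A block triangular matrix with increasing diagonal blocks is increasing. Hence a based extension of matched complexes is matched.
\end{lem}

\begin{proof}
Since $\rho(g)(x+m)=\rho(g)x+m$ for $m\in\Z$, we can add an integer to all heights of one block. With suitable integers, the finitely many inequalities between different blocks are satisfied.
\end{proof}

\subsection{Layers}\label{ss: layers}

Consider the $\Z$-basis of a complex $C$ formed by the translates of its $R$-basis. Suppose that it is divided into finite \emph{layers}, freely permuted by $\Gamma$, and that the layers have real heights, $\rho$-equivariantly. We call $C$ \emph{layered} if $\partial$ maps every layer into the span of itself and of layers of greater height. Each layer then carries a finite complex of free abelian groups.

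\begin{lem}\label{l: layers}
A layered complex with acyclic layers becomes matched after an integral change of basis inside the layers.
\end{lem}

\begin{proof}
Each layer is a direct sum of complexes $\Z p\to\Z q$, $p\mapsto q$. Choose these bases equivariantly. Then $\partial p-q$ only involves layers of greater height.
\end{proof}

This change of basis is simple because the Whitehead group of the trivial group vanishes.

\begin{ex}\label{ex: layers}
Let $\FF$ be $\rho$-monotone, and take $K$ as in Section~\ref{ss: triangulations}. The layer of a vertex $v$ of $\widetilde K$ consists of the simplices whose lowest vertex is $v$, and its height is $D(v)$. Its complex is the augmented chain complex of the upper link, shifted by one. So $C(K)$ is layered with acyclic layers.
\end{ex}

\subsection{Geometric matchings}

From now on, the attaching map of every $(k+1)$-cell is assumed to be transverse to the centers of the $k$-cells.

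\begin{defn}
Let $Y$ be a finite CW complex with fundamental group $\Gamma$. It is \emph{matched upward} if its cells are divided into pairs, with lifts $(p_i,q_i)$ and heights $x_i\in\R$, so that:
\begin{enumerate}[(a)]
\item $\dim p_i=\dim q_i+1$, and the attaching map of $p_i$ meets the center of $q_i$ exactly once;
\item if it meets the center of another cell $gq_j$ with $\dim q_j=\dim q_i$, then $\rho(g)x_j>x_i$.
\end{enumerate}
Reversing the last inequality, we say that $Y$ is \emph{matched downward}. The same terms are used for handle decompositions ordered by index, with belt spheres in place of centers.
\end{defn}

If $Y$ is matched upward, then $C(Y)$ is matched. If $Y$ is matched downward, then the dual of $C(Y)$ is matched.

\section{Foliations defined by matchings}\label{s: foliations}

\subsection{Flows and submersions}

\begin{lem}\label{l: submersion}
Let $X$ be a vector field on $M$, and let $\phi$ be the flow of its lift to $\wM$. Suppose that $f\circ\phi^T>f$ for some $T>0$ and some smooth $\rho$-equivariant function $f$. Then $M$ has a $\rho$-foliation transverse to $X$.
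\end{lem}

\begin{proof}
The horizontal lift of $X$ to $\EE\equiv M\times\R_y$ has the form $X+v\partial_y$. An equivariant function corresponds to some $u:M\to\R$, and it has positive derivative along $X$ just when $Xu>v(\cdot,u)$.

Let $u_0$ correspond to $f$. The time $T$ map of $X+v\partial_y$ sends the graph of $u_0$ strictly below itself. The same holds for $X+(v+\epsilon)\partial_y$ if $\epsilon>0$ is small. For $0\le t\le2T$, let $u_t$ be the function whose graph is the time $t$ image of the graph of $u_0$ under this perturbed flow. The flow preserves the order of the fibers, so $u_{T+t}<u_t$ for $0\le t\le T$.

The function $u=\max_{0\le t\le T}u_t$ is Lipschitz. For $0\le s\le T$, the time $s$ image of its graph is the graph of $\max_{s\le t\le T+s}u_t\le u$. Hence $Xu\ge v(\cdot,u)+\epsilon$ wherever $u$ is differentiable. Smooth $u$ by convolution in charts and a partition of unity. Since $du$ is bounded and $X$ and $v$ are continuous, a close enough smoothing $u'$ satisfies $Xu'>v(\cdot,u')$.
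\end{proof}

\subsection{Cancellation of all pairs}

Let $X_0$ be the descending gradient of a Morse function on $M$, with the standard form near its zeros. Its orbits have uniformly bounded length. Suppose that the zeros are divided into pairs of consecutive indices, and that a transverse connecting orbit $\gamma_i$ is chosen for each pair. The lifts to $\wM$ of the arcs $\bar\gamma_i$ will be called \emph{links}.

\begin{prop}\label{p: flow}
Suppose that the links have real heights, $\rho$-equivariantly, so that every connecting orbit in $\wM$ that is not contained in a link goes from a link to a link of greater height. Then $M$ has a $\rho$-foliation.
\end{prop}

\begin{proof}
Take disjoint small compact neighborhoods $U_i$ of the arcs $\bar\gamma_i$, evenly covered by $\wM$. They satisfy the hypothesis of Lemma~\ref{l: cancellation}. A lift of a neighborhood of $\bar\gamma_i$ is given the height of its link.

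\begin{claim}\label{cl: V}
There are compact neighborhoods $V_i\subset U_i$ of $\bar\gamma_i$ with the following property. An $X_0$-orbit segment from a lift $\widetilde V$ of some $V_i$ to a lift $\widetilde V'$ of some $V_j$ either ends at a greater height, or else $\widetilde V'=\widetilde V$ and the segment stays in the corresponding lift of $U_i$.
\end{claim}

Otherwise there is a sequence of segments violating this property whose ends converge to links. By the bound on the lengths, we can assume that these are two fixed links, and that the segments converge to a piece of a broken orbit. This piece is made of connecting orbits and parts of links. So either it ends at a greater height, or it is contained in the first link. Both cases are contradictory, which proves the claim.

Apply Lemma~\ref{l: cancellation} in each $V_i$, obtaining a vector field $X$ with lifted flow $\phi$. There is some $T>0$ such that every $X$-orbit segment of duration $T$ meets $\bigcup_iV_i$ and is not contained in $\bigcup_iU_i$. The first property holds because the Morse function decreases at a definite rate outside $\bigcup_iV_i$, and the second one by compactness.

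For $p\in\wM$, consider the lifts of the sets $V_i$ met by $\phi^t(p)$. Let $a(p)$ be the largest height of those met for $0\le t\le T$, and let $b(p)$ be the smallest height of those met for $2T\le t\le3T$. Between visits to these lifts, the orbit follows $X_0$. By Claim~\ref{cl: V}, the heights of the visits do not decrease, and they stay constant only while the orbit remains in one lift of some $U_i$. Therefore
\[
a(p)<b(p)\le a(\phi^{2T}(p))\;.
\]
Both functions are equivariant. Since the sets $V_i$ are closed, $a$ is upper semicontinuous and $b$ is lower semicontinuous. Using a partition of unity in $\EE\equiv M\times\R$, we get a smooth equivariant $f$ with $a<f<b$. Then $f\circ\phi^{2T}>f$, and Lemma~\ref{l: submersion} applies.
\end{proof}

\subsection{Handlebodies}

\begin{lem}\label{l: thickening}
Let $Y$ be a finite CW complex with $2\dim Y<n$. Every map $Y\to M$ is homotopic to a homotopy equivalence onto a handlebody $A\subset M$ of codimension zero, with one $k$-handle for each $k$-cell. The intersections of attaching spheres with belt spheres correspond, also in the cover, to the points where attaching maps meet centers of cells.
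\end{lem}

\begin{proof}
Suppose that the $k$-skeleton has been mapped into a handlebody $A_k$, so that the cocore of each $k$-handle is met only by the center of the corresponding cell, transversely. By general position, the attaching maps of the $(k+1)$-cells can be moved slightly off the spine of $A_k$. Then push them into $\partial A_k$ with the ascending gradient flow. The cocores are invariant by this flow, so the intersections with them do not change.

Since $2(k+1)<n$, general position makes these maps disjoint embeddings. It also moves the cells off the spine, hence out of $A_k$, and makes them disjoint embedded disks. Their tubular neighborhoods are the new handles.
\end{proof}

Let $n\ge6$, and let $j_\pm:Y_\pm\to M$ be maps that induce isomorphisms on $\pi_1$, with $2\dim Y_\pm<n$. Applying Lemma~\ref{l: thickening} to $Y_+\sqcup Y_-$, we get disjoint handlebodies $A_\pm$ and a decomposition
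\begin{equation}\label{decomposition}
M=A_+\cup W\cup A_-\;,\quad\partial W=\partial A_+\sqcup\partial A_-\;.
\end{equation}
The spines have codimension at least three. So $W$ and both of its boundary components have fundamental group $\Gamma$.

\begin{prop}\label{p: existence}
Suppose that $Y_+$ is matched upward, $Y_-$ is matched downward, and $C(W,\partial A_+)$ is simple homotopy equivalent to a matched complex in degrees $2,\dots,n-2$. Then $M$ has a $\rho$-foliation.
\end{prop}

\begin{proof}
By Lemma~\ref{l: realization}, $W$ has a handle decomposition relative to $\partial A_+$ that is matched upward. The handles of $A_+$, and the duals of the handles of $A_-$, are also matched upward. Together they give a Morse function on $M$, whose descending gradient can be assumed to be Morse--Smale. Let $\gamma_i$ be the orbit from $p_i$ to $q_i$, and give the height $\rho(g)x_i$ to the link that joins $gp_i$ to $gq_i$.

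Define the \emph{rank} of a pair by the part of~\eqref{decomposition} that contains it, ordered from $A_+$ to $A_-$, and then by the index of $q_i$. Connecting orbits lower the index. So they never raise the rank, and those preserving it go from some $p_i$ to some $gq_j$ of the preceding index. The latter satisfy the hypothesis of Proposition~\ref{p: flow} by the definition of a matching.

By the bound on the lengths, only finitely many $\Gamma$-orbits of pairs of links are joined by connecting orbits. Add to each $x_i$ an integer that depends only on the rank, and grows fast as the rank decreases. Then all remaining connecting orbits also raise the height, and Proposition~\ref{p: flow} applies.
\end{proof}

\section{Global criterion}\label{s: global}

In this section $n\ge8$ and $\Gamma$ is arbitrary.

\subsection{The middle complex}\label{ss: middle}

Let $j_\pm:Y_\pm\to M$ be maps from finite complexes of dimension at most three that induce isomorphisms on $\pi_1$. Write $C^{n-*}$ for the $n$-dual of a complex $C$, twisted by the orientation character of $M$. There are chain maps
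\begin{equation}\label{a b}
C(Y_+)\xrightarrow{a}C(M)\xrightarrow{b}C(Y_-)^{n-*}\;,
\end{equation}
where $a$ is induced by $j_+$, and $b$ is the inverse of Poincar\'e duality followed by the dual of $j_-$. The first complex lies in degrees $\le3$ and the last one in degrees $\ge5$. Hence $ba=0$, and $b$ extends to $\Cone(a)$, uniquely up to homotopy. The cone of this extension, shifted down by one, is the \emph{middle complex} of $(j_+,j_-)$. It is the total complex of~\eqref{a b}.

Its simple homotopy type depends only on the homotopy classes of $j_\pm$. It is unchanged if $j_\pm$ are composed with a simple homotopy equivalence of closed manifolds, because such a map commutes with Poincar\'e duality up to sign. For a handle decomposition adapted to~\eqref{decomposition}, $a$ is the inclusion of a based subcomplex and $b$ is the projection to a based quotient. So the middle complex is simple homotopy equivalent to $C(W,\partial A_+)$.

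\subsection{Matchings in low dimensions}

\begin{lem}\label{l: trading}
Let $K$ be a finite CW complex with fundamental group $\Gamma$, and let $C(K)$ be layered. Suppose that each layer is the set of cells of $L\sm L_0$ for some finite contractible subcomplexes $L_0\subset L\subset\widetilde K$, where the cells of $L_0$ have greater height. Then there is a complex $Y$ matched upward, obtained by attaching $2$-cells and $3$-cells to the $2$-skeleton $K^{(2)}$. The inclusion of $K^{(2)}$ extends to a cellular map $j:Y\to K$ that is an isomorphism on $\pi_1$. The new cells can be distributed among the layers so that $C(Y)$ is layered with acyclic layers, and $j$ maps each layer into the span of the same layer and of higher ones.
\end{lem}

\begin{proof}
We work with one layer in each $\Gamma$-orbit. Choose a forest that joins every vertex of $L\sm L_0$ to $L_0$, and pair each of these vertices with its edge towards $L_0$. The union $L_1$ of $L_0$ and this forest is contractible.

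For every remaining edge $e$ of the layer, join its ends by an edge path in $L_1$, and attach a new $2$-cell along the resulting loop. Pair it with $e$. The union $L_2$ of $L_1$, these edges and these new cells collapses to $L_1$, and it contains $L^{(1)}$.

For every old $2$-cell $c$ of the layer, its attaching loop is null-homotopic in the $2$-skeleton of $L_2$. Attach a new $3$-cell along the sphere formed by $c$ and such a null-homotopy, and pair it with $c$.

Since $L$ is contractible, the inclusion extends to a cellular map of the new cells into $L$. Give to each pair the height of its layer, slightly perturbed for the vertices so that it increases towards $L_0$. Apart from its partner, the attaching map of a new cell only meets lower members of pairs of the same dimension inside $L_0$. Thus $Y$ is matched upward. The assertions about layers are clear from the construction. Finally, $\pi_1K^{(2)}\to\pi_1Y$ is onto, and its composite with $j_*$ is an isomorphism.
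\end{proof}

\subsection{Existence of $\rho$-foliations}

\begin{thm}\label{t: criterion}
For $n\ge8$ and any $\rho:\Gamma\to G$, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $M$ has a $\rho$-foliation.
\item $M$ has a $\rho$-monotone foliation.
\item There are finite complexes of dimension at most three, $Y_+$ matched upward and $Y_-$ matched downward, and maps $j_\pm:Y_\pm\to M$ inducing isomorphisms on $\pi_1$, whose middle complex is simple homotopy equivalent to a matched complex in degrees $2,\dots,n-2$.
\end{enumerate}
\end{thm}

\begin{proof}
Obviously (i) implies~(ii), and (iii) implies~(i) by Proposition~\ref{p: existence} and Section~\ref{ss: middle}.

Assume~(ii), and consider the layers of Example~\ref{ex: layers}. For the layer of $v$, let $L_0$ be the upper link and $L=v*L_0$. Then Lemma~\ref{l: trading} gives $j_+:Y_+\to K$.

Let $K^*$ be the dual cell decomposition, and put each dual cell $\sigma^*$ in the layer of $\sigma$. The layer of $v$ is now the set of cells of $L\sm L_0$, where $L$ is the closed cell $v^*$, and $L_0$ is the union of the closed cells dual to the edges entering $v$. The cells of $L_0$ have smaller height. Moreover $L_0$ is contractible, being a derived neighborhood of the lower link in the link of $v$. So Lemma~\ref{l: trading}, with the order of $\R$ reversed, gives $j_-:Y_-\to K^*$, with $Y_-$ matched downward.

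Poincar\'e duality is represented by the based isomorphism $C(K)\equiv C(K^*)^{n-*}$, which preserves the layers. Hence the total complex of~\eqref{a b} is layered with acyclic layers. It has the cone of the identity of $C(K^{(2)})$ as a based subcomplex. Dually, the $2$-skeleton of $K^*$ gives a based quotient of the same kind. Both are layered with acyclic layers, and removing them is a simple homotopy equivalence.

The remaining basis consists of the simplices of dimensions $3,\dots,n-3$, the new cells of $Y_+$ in degrees $3$ and $4$, and the duals of the new cells of $Y_-$ in degrees $n-4$ and $n-3$. Its layers are still acyclic, and (iii) follows from Lemma~\ref{l: layers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: invariance}]
Condition~(iii) of Theorem~\ref{t: criterion} passes from $N$ to $M$ by Section~\ref{ss: middle}. This gives the assertions on $\rho$-foliations and projective foliations. For flows, use also Lemma~\ref{l: models}~(ii),(iii).
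\end{proof}

\section{Case of a free abelian fundamental group}\label{s: abelian}

Let $\Gamma\cong\Z^r$. Then $R$ is a regular Noetherian unique factorization domain with units $\pm\Gamma$. Finitely generated projective modules over $R$ and $R[t]$ are stably free, and the Whitehead group of $\Gamma$ vanishes \cite{BHS}. In particular, every chain homotopy equivalence is simple.

Let $S=S_{\xi,\eta}$ be the set of nonzero $u\in R$ such that $\ini_\eta u$ is the product of a $\xi$-monic element and a $(-\xi)$-monic element. Since $\ini_\eta$ and $\ini_{\pm\xi}$ are multiplicative, $S$ is closed under products and under taking divisors. A complex $C$ is \emph{$S$-acyclic} if $S^{-1}C$ is acyclic; equivalently, some element of $S$ annihilates $H_*(C)$.

\subsection{Determinants}

Associate to a square matrix $B$ the directed graph with an edge from $i$ to $j$ of weight $g$ whenever $g$ occurs in $b_{ij}$. Every term of $\det(I-B)$ other than $1$ comes from a family of disjoint cycles of this graph.

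\begin{lem}\label{l: determinant}
If $B$ is increasing for $\rho_{\xi,\eta}$, then $\det(I-B)\in S$. Hence matched complexes are $S$-acyclic.
\end{lem}

\begin{proof}
Call $\eta(g)+\lfloor x_j\rfloor-\lfloor x_i\rfloor$ the level of an edge. It is non-negative because $\lfloor\rho_{\xi,\eta}(g)x_j\rfloor=\eta(g)+\lfloor x_j\rfloor$. The levels along a cycle add up to the value of $\eta$ on its weight. So $\eta\ge0$ on all terms of $\det(I-B)$, and the part where $\eta=0$ is $\det(I-B^0)$, where $B^0$ keeps the edges of level zero.

Along these edges, the fractional parts of the heights satisfy $\psi^{\xi(g)}(\{x_j\})>\{x_i\}$. Thus $B^0$ is block triangular for the partition of $[0,1)$ into $\{0\}$, $(0,1/2)$, $\{1/2\}$ and $(1/2,1)$. The blocks of the two points vanish. On the weights of the cycles of the other two blocks, $\xi$ is positive and negative, respectively. Hence $\det(I-B^0)$ is the product of a $\xi$-monic and a $(-\xi)$-monic element.

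For a matched complex, the subcomplexes spanned by $C_{\le k}$ and $P_{k+1}$ form a filtration whose quotients are given by the matrices $I-B_k$. This proves the last assertion.
\end{proof}

\subsection{Good matrices}

In this subsection, $\xi$ and $\eta$ are integral and $\xi$ does not vanish on $\ker\eta$. Note that $S_{\xi,m\eta}=S$ for all $m\ge1$. The terms ``increasing'' and ``matched'' will refer to $\rho_{\xi,m\eta}$ for all large enough $m$.

Two square matrices are \emph{stably equivalent} if, after adding identity blocks, they differ by multiplication on both sides by invertible matrices. By Schanuel's lemma, injective square matrices with isomorphic cokernels are stably equivalent. Call a matrix over $R$ \emph{good} if it is stably equivalent to $I-B$ with $B$ increasing. By Lemma~\ref{l: extensions}, a block triangular matrix with good diagonal blocks is good. So is a product $TT'$ of good matrices, since it is stably equivalent to a block triangular matrix with diagonal blocks $T$ and $T'$.

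\begin{prop}\label{p: good}
\begin{enumerate}[(i)]
\item Every $u\in S$ is good as a $1\times1$ matrix.
\item For every invertible matrix $T$ over $S^{-1}R$, there are $u\in S$ and an identity matrix $I$ such that $u(T\oplus I)$ is a good matrix over $R$.
\end{enumerate}
\end{prop}

\begin{proof}
We first treat $\eta=0$, and then reduce the general case to it.

\emph{Step 1: if $\eta=0$, a matrix $T$ with $(\pm\xi)$-monic determinant is good.} Write $R=R_0[s^{\pm1}]$, where $R_0=\Z[\ker\xi]$ and $\pm\xi(s)>0$. The module $Q=\coker T$ is annihilated by some $1-sb$ with $b\in R_0[s]$. So $Q$ is finitely generated over $R_0[s]$. Its localizations at the primes containing $s$ vanish, and the other ones are localizations over $R$. Hence $Q$ has projective dimension at most one over $R_0[s]$, and therefore an injective square presentation matrix $T'(s)$. Since $Q=sQ$, the matrix $T'(0)$ is invertible, and $T'(0)^{-1}T'(s)=I-B$ with $B$ over $sR_0[s]$. This $B$ is increasing, with all heights equal to $1/4$ or all equal to $3/4$. In particular, (i) holds if $\eta=0$.

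\emph{Step 2: lifting.} If $\eta\ne0$, write $R=R'[t^{\pm1}]$, where $R'=\Z[\ker\eta]$ and $\eta(t)>0$, and let $S'=S\cap R'$. This is the set defined for $R'$ by $\xi$ and $\eta=0$. A matrix $T(t)$ over $R'[t]$ is good if $T(0)$ is good over $R'$. Indeed, the same stable equivalence transforms it into $I-B_0-tB_1$, where $B_0$ is increasing over $R'$ and $B_1$ is a matrix over $R'[t]$. The heights of $B_0$ also work for $B_0+tB_1$ when $m$ is large, because $\psi^s$ moves points by less than $1/2$. Up to a unit, every $u\in S$ lies in $R'[t]$ and has $u(0)\in S'$. So~(i) holds in general.

\emph{Step 3: reduction of~(ii) to generators.} Let $\GG\subset\GL(S^{-1}R)$ be the set of matrices satisfying~(ii). By~(i), it is closed under stabilization and products. It contains $\GL(R)$ and the scalar matrices $u^{\pm1}I$ for $u\in S$. It also contains the elementary matrices, since clearing the denominator gives a triangular matrix with diagonal entries in $S$. Thus $\GG$ is the inverse image of a submonoid of $K_1(S^{-1}R)$. Consider the exact localization sequence \cite[Chapter~IX]{Bas}
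\[
K_1(R)\to K_1(S^{-1}R)\to K_0(\TT)\;,
\]
where $\TT$ is the category of finitely generated $S$-torsion modules, and the second map sends a matrix over $R$ to its cokernel. It is enough to find a family of \emph{special} matrices $T$ over $R$, with $T^{\pm1}\in\GG$, whose cokernels generate $K_0(\TT)$.

We will use the following observation over $R$ and over $R'[t]$. A finitely generated module annihilated by $u\ne0$ is a quotient of a sum of copies of the cyclic module defined by $u$. The kernel has smaller projective dimension, unless that dimension is already at most one. So the module has a finite resolution by cokernels of square matrices whose determinants divide powers of $u$.

\emph{Step 4: (ii) for $\eta=0$.} Call $T$ special if $\det T$ is $\xi$-monic or $(-\xi)$-monic. Then $T$ and $\adj T$ are good by Step~1, so $T^{\pm1}\in\GG$. The group $K_0(\TT)$ is generated by the modules $R/\mathfrak p$ for the primes $\mathfrak p$ that meet $S$. Such a prime contains a $\xi$-monic or a $(-\xi)$-monic element, and the observation applies.

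\emph{Step 5: (ii) for $\eta\ne0$.} Call $T$ special if it is a matrix over $R'[t]$ with $\det T(0)\in S'$. Step~4 for $R'$ and Step~2 show that $T\in\GG$. Since $\adj T$ is also special, $T^{-1}\in\GG$. Every module in $\TT$ is induced from a finitely generated $R'[t]$-module annihilated by some $u\in R'[t]$ with $u(0)\in S'$. The observation over $R'[t]$ concludes the proof.
\end{proof}

\begin{prop}\label{p: S-acyclic}
If $n\ge6$, every $S$-acyclic complex in degrees $2,\dots,n-2$ is chain homotopy equivalent to a matched complex in the same degrees.
\end{prop}

\begin{proof}
By Lemma~\ref{l: extensions}, the complexes satisfying the conclusion are closed under extensions. They include the two term complexes in this range given by good matrices.

Let $C$ be $S$-acyclic and concentrated in degrees $k,\dots,n-2$, with $2\le k\le n-4$. Take $u\in S$ that annihilates $H_k(C)$, and let $E$ be the complex $u:C_k\to C_k$ in degrees $k+1$ and $k$. It is given by a good matrix. The identity of $C_k$ extends to a chain map $E\to C$. Cancelling this identity, its cone becomes an $S$-acyclic complex $C'$ in degrees $k+1,\dots,n-2$. Since $C$ is equivalent to an extension of $C'$ by $E$, induction reduces the problem to a complex in degrees $n-2$ and $n-3$.

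Such a complex is given by a square matrix $T$ that is invertible over $S^{-1}R$. After stabilizing, $uT$ is good for some $u\in S$ by Proposition~\ref{p: good}. The exact sequence
\[
0\to\coker T\to\coker(uT)\to\coker(uI)\to0
\]
shows that the complex is equivalent to an extension of $uT$, in degrees $n-2$ and $n-3$, by $uI$, in degrees $n-3$ and $n-4$. Both matrices are good, and $n-4\ge2$.
\end{proof}

\subsection{Existence of transversely simple foliated flows}

\begin{proof}[Proof of Theorem~\ref{t: abelian}]
Suppose that $M$ has a transversely simple foliated flow. By Lemma~\ref{l: models}~(iii), Example~\ref{ex: layers} and Lemmas~\ref{l: layers} and~\ref{l: determinant}, some $u\in S_{\xi,\eta}$ annihilates $H_*(\wM;\Z)$, where $\xi$ is real valued. The condition $u\in S_{\xi,\eta}$ is open in $\xi$ and invariant by positive rescaling. So $\xi$ can be taken integral.

Conversely, let $u$, $\xi$ and $\eta$ be as in the statement. If $\xi$ vanishes on $\ker\eta$, then $u$ is $\eta$-monic. In this case $\eta\ne0$ because $u$ is not a unit, and we replace $(\xi,\eta)$ by $(\eta,0)$. Thus we can write $\Gamma=\Gamma'\times\langle g\rangle$ with $\eta(g)=0$ and $\xi(g)>0$.

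Let $Y_0$ be the product of the $2$-skeleton of the torus $T^{r-1}$, with its standard cells, and the circle of $g$. Pair each cell $e$ of the first factor with $e\times S^1$. Among the lower members of pairs of dimension $\dim e$, the boundary of $e\times S^1$ only meets $e$ and $ge$, once each. So $Y_0$ is matched upward, with all heights $1/4$. Map its $2$-skeleton to $M$, inducing the identity of $\Gamma$. If $r\le2$, this is all of $Y_0$, and we take $Y_+=Y_0$.

For $r\ge3$, let $\alpha_i\in\pi_2(M)=H_2(\wM;\Z)$ be the images of the attaching maps of the $3$-cells of $Y_0$. They are annihilated by $u$. By Proposition~\ref{p: good}~(i), there are an increasing $l\times l$ matrix $B$ and a homomorphism $R^l\to\pi_2(M)$ that vanishes on the rows of $I-B$ and sends some elements $z_i$ to $-\alpha_i$. Wedge $l$ two-spheres to $Y_0^{(2)}$, and map them to $M$ by this homomorphism. Add $z_i$ to the attaching map of the $i$th $3$-cell, and attach $l$ more $3$-cells along the rows of $I-B$, meeting the centers of the spheres as few times as possible. The map to $M$ extends to the resulting complex $Y_+$. It is matched upward by the argument of Lemma~\ref{l: extensions}.

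By Poincar\'e duality, $C(M)$ is also $S_{\xi,-\eta}$-acyclic. The reflection $x\mapsto-x$ conjugates $\rho_{\xi,-m\eta}$ to $\rho_{\xi,m\eta}$. So the same construction gives a complex $Y_-$ matched downward.

We have $2\dim Y_\pm<n$, and we get a decomposition~\eqref{decomposition}. The complexes $C(A_+)$ and $C(A_-,\partial A_-)$ are $S$-acyclic by Lemma~\ref{l: determinant}, and $C(M)$ is $S$-acyclic by hypothesis. Hence so is $C(W,\partial A_+)$. It is equivalent to a complex in degrees $2,\dots,n-2$ by the elimination of handles in Lemma~\ref{l: realization}. By Propositions~\ref{p: S-acyclic} and~\ref{p: existence}, $M$ has a $\rho_{\xi,m\eta}$-foliation for large $m$. By Lemma~\ref{l: models}~(i),(ii), it can be chosen analytic, and it has a transversely simple foliated flow.
\end{proof}

\section{Existence of analytic foliations}\label{s: analytic}

Let $\Gamma=\langle t\rangle\cong\Z$, and let $S=S_{\xi,0}$ with $\xi(t)=1$. Thus $S$ consists of the products of a Laurent polynomial with lowest coefficient $\pm1$ and one with highest coefficient $\pm1$.

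\begin{lem}\label{l: eigenvalues}
Condition~(iv) of Theorem~\ref{t: cyclic} holds if and only if $C(M)$ is $S$-acyclic.
\end{lem}

\begin{proof}
$C(M)$ is $S$-acyclic just when every prime in the support of $H_*(\wM;\Z)$ meets $S$. A prime lies in this support just when $C(M)$ is not acyclic over its residue field. There are three kinds of primes.

A maximal ideal of $R$ has finite residue field, so it contains some $1-t^m\in S$.

The primes $0$ and $(\ell)$ do not meet $S$. None of them is in the support just when all groups $H_*(\wM;\F_\ell)$ are finite. Assume this.

The remaining primes are generated by primitive irreducible non-constant polynomials $f$. The prime $(f)$ is in the support just when the roots of $f$ are eigenvalues of $t$ on $H_*(\wM;\C)$. It meets $S$ just when the highest or the lowest coefficient of $f$ is $\pm1$. This means that the roots of $f$, or their inverses, are algebraic integers.
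\end{proof}

\begin{prop}\label{p: necessity}
If $M$ has a foliation without null-homotopic closed transversals, then $C(M)$ is $S$-acyclic.
\end{prop}

\begin{proof}
Passing to a double cover replaces $t$ by $t^2$, and the substitution of $t^2$ for $t$ preserves $S$. So we can assume that the foliation is transversely oriented. Take $K$ as in Section~\ref{ss: triangulations}, and group the simplices of $\widetilde K$ by their lowest vertex. As in Lemma~\ref{l: layers} and Example~\ref{ex: layers}, a change of basis gives a filtration of $C(K)$ whose quotients are square matrices $I-B$. Every walk in the graph of $B$ gives a directed edge path in $\widetilde K$. Hence no closed walk has weight $t^0$.

A strongly connected component of this graph cannot contain cycles with exponents of both signs. Otherwise, running along them many times, we would get closed walks at one vertex with exponents $a>0$ and $-b<0$. Then $b$ copies of the first one and $a$ copies of the second one would have exponent zero.

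Now $\det(I-B)$ is the product of the determinants of the strongly connected components. Each factor belongs to $1+t\Z[t]$ or to $1+t^{-1}\Z[t^{-1}]$. So $\det(I-B)\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: cyclic}]
An analytic foliation has no null-homotopic closed transversals \cite{Hae}, so (i) implies~(iii). By Lemma~\ref{l: models}~(iii), condition~(ii) also implies~(iii). Proposition~\ref{p: necessity} and Lemma~\ref{l: eigenvalues} show that (iii) implies~(iv). Finally, (iv) implies (i) and~(ii) by Lemma~\ref{l: eigenvalues} and Theorem~\ref{t: abelian}.
\end{proof}

\begin{ex}\label{ex: Delta}
Let $\Delta\in\Z[t]$ with $\Delta(1)=1$, and let $n\ge6$. Attach a $3$-cell to $S^1\vee S^2$ along $\Delta\in R=\pi_2(S^1\vee S^2)$. Let $M_\Delta$ be the boundary of a smooth regular neighborhood of the resulting complex in $\R^{n+1}$. It has infinite cyclic fundamental group and the integral homology of $S^1\times S^{n-1}$. So it has smooth foliations by \cite{Thu2}. By Lefschetz duality, the homology of its universal cover is $\Z$ in degrees $0$ and $n-1$, $R/(\Delta(t))$ in degree $2$, $R/(\Delta(t^{-1}))$ in degree $n-3$, and zero otherwise. Theorem~\ref{t: cyclic} and \cite{BL} give the following.
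\begin{enumerate}[(i)]
\item For $\Delta=t^2-t+1$, the manifold $M_\Delta$ fibers over $S^1$.
\item For $\Delta=2t-1$, it does not fiber over $S^1$. But it has an analytic foliation with a transversely simple foliated flow.
\item For $\Delta=3t-2$, it has neither an analytic foliation nor a transversely simple foliated flow, because $2/3$ is an eigenvalue.
\end{enumerate}
\end{ex}

\begin{thebibliography}{99}

\bibitem{AKL} J.A. \'Alvarez L\'opez, Y.A. Kordyukov and E. Leichtnam, \emph{Simple foliated flows}, Tohoku Math. J. (2) \textbf{74} (2022), 53--81. The numbering refers to the arXiv version of 2019.

\bibitem{AKL2} J.A. \'Alvarez L\'opez, Y.A. Kordyukov and E. Leichtnam, \emph{A trace formula for foliated flows}, arXiv:2402.06671.

\bibitem{Asi} D. Asimov, \emph{Round handles and non-singular Morse--Smale flows}, Ann. of Math. (2) \textbf{102} (1975), 41--54.

\bibitem{Bas} H. Bass, \emph{Algebraic $K$-theory}, Benjamin, New York, 1968.

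\bibitem{BHS} H. Bass, A. Heller and R.G. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES \textbf{22} (1964), 61--79.

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem{BL} W. Browder and J. Levine, \emph{Fibering manifolds over a circle}, Comment. Math. Helv. \textbf{40} (1966), 153--160.

\bibitem{Den} C. Deninger, \emph{Number theory and dynamical systems on foliated spaces}, arXiv:math/0204110.

\bibitem{FR} M. Farber and A. Ranicki, \emph{The Morse--Novikov theory of circle-valued functions and noncommutative localization}, Proc. Steklov Inst. Math. \textbf{225} (1999), 363--371.

\bibitem{Far} F.T. Farrell, \emph{The obstruction to fibering a manifold over a circle}, Indiana Univ. Math. J. \textbf{21} (1971), 315--346.

\bibitem{For} R. Forman, \emph{Combinatorial vector fields and dynamical systems}, Math. Z. \textbf{228} (1998), 629--681.

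\bibitem{Fra} J. Franks, \emph{Homology and dynamical systems}, CBMS Regional Conf. Ser. in Math. 49, Amer. Math. Soc., 1982.

\bibitem{Fri} D. Fried, \emph{The geometry of cross sections to flows}, Topology \textbf{21} (1982), 353--371.

\bibitem{Gra} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. (2) \textbf{68} (1958), 460--472.

\bibitem{Hae} A. Haefliger, \emph{Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"{\i}des}, Comment. Math. Helv. \textbf{32} (1958), 248--329.

\bibitem{Ker} M. Kervaire, \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}, Comment. Math. Helv. \textbf{40} (1965), 31--42.

\bibitem{Lat} F. Latour, \emph{Existence de $1$-formes ferm\'ees non singuli\`eres dans une classe de cohomologie de de Rham}, Publ. Math. IH\'ES \textbf{80} (1994), 135--194.

\bibitem{Mil} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.

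\bibitem{Paj} A.V. Pazhitnov, \emph{On the sharpness of Novikov type inequalities for manifolds with free abelian fundamental group}, Math. USSR-Sb. \textbf{68} (1991), 351--389.

\bibitem{PT} J.F. Plante and W.P. Thurston, \emph{Polynomial growth in holonomy groups of foliations}, Comment. Math. Helv. \textbf{51} (1976), 567--584.

\bibitem{Thu1} W.P. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. \textbf{49} (1974), 214--231.

\bibitem{Thu2} W.P. Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. (2) \textbf{104} (1976), 249--268.

\bibitem{Wal} C.T.C. Wall, \emph{Formal deformations}, Proc. London Math. Soc. (3) \textbf{16} (1966), 342--352.

\end{thebibliography}

\end{document}
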